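\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}
\newcommand{\Rz}{\mathbb R}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\tP}{\widetilde P}
\newcommand{\Sum}{\operatorname{Sum}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title{Tempered classes, $K$-amenable groupoids and the UCT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Barlak and Li proved the UCT for nuclear C*-algebras of twisted \'etale groupoids. We consider an arbitrary second countable, locally compact, Hausdorff groupoid $G$ with a Haar system. We show that its twisted C*-algebras, full or reduced, satisfy the UCT once any tempered element of the Kasparov ring of $G$ is inverted. In particular, they satisfy the UCT if $G$ is $K$-amenable. The proof analyses large tensor powers of a Kasparov cycle and does not use the theorems of Higson--Kasparov and Tu on the Baum--Connes conjecture. It also yields that conjecture, with coefficients, for $K$-amenable \'etale groupoids.
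\end{abstract}

\maketitle

\section{Introduction}

A separable C*-algebra $M$ satisfies the universal coefficient theorem (UCT) of Rosenberg and Schochet \cite{RS} if, for all separable $C$, the group $KK_*(M,C)$ is the natural extension of $\operatorname{Hom}(K_*(M),K_*(C))$ by $\operatorname{Ext}(K_*(M),K_{*-1}(C))$. This happens precisely when $KK_*(M,C)=0$ for all separable $C$ with $K_*(C)=0$, see \cite[Theorem~23.10.5]{Bla}. Inductive limits of separable type I algebras satisfy the UCT, whereas the reduced C*-algebras of lattices in $Sp(n,1)$, $n\geq 2$, do not \cite{Sk}. The UCT problem asks whether nuclearity is sufficient.

Groupoids are the main source of positive results. Building on work of Higson and Kasparov \cite{HK}, Tu \cite{Tu} established the UCT for C*-algebras of groupoids with the Haagerup property. Barlak and Li \cite[Theorem~1.1]{BL} proved it for $C^*_r(G,\Sigma)$ whenever $(G,\Sigma)$ is a twisted \'etale Hausdorff groupoid and this algebra is nuclear. Kwa\'sniewski, Li and Skalski \cite[Theorem~B]{KLS} replaced nuclearity by the Haagerup property of $G$ and allowed type I coefficients. B\"onicke and Proietti \cite[Theorem~A]{BP} derived the UCT for twisted \'etale groupoids from the strong Baum--Connes conjecture. So one needs either a proper affine action on a field of Hilbert spaces, or an assumption on the assembly map itself.

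Our hypothesis involves only the decay of matrix coefficients. Let $G$ be a second countable, locally compact, Hausdorff groupoid with a Haar system and unit space $X$. The Kasparov ring $R(G)=KK^G(C_0(X),C_0(X))$ acts by $KK$-endomorphisms on every twisted C*-algebra $M$ of $G$. We call $x\in R(G)$ \emph{tempered} if it is represented on a module which is weakly contained in the regular module or, more generally, in a module whose coefficients vanish at infinity (Definition~\ref{def:tempered}). We write $M[x^{-1}]$ for the homotopy colimit of $M\xrightarrow{x}M\xrightarrow{x}\cdots$ in $KK$. Our main result is the following.

\begin{theorem}\label{intro:main}
Let $G$ be as above, let $\Sigma$ be a twist over $G$, and let $M$ be $C^*(G,\Sigma)$ or $C^*_r(G,\Sigma)$. Then $M[x^{-1}]$ satisfies the UCT for every tempered $x\in R(G)$. In particular, $M$ satisfies the UCT if some tempered class acts invertibly on it.
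\end{theorem}

The theorem also holds with type I coefficients (Theorem~\ref{thm:main}). If $G$ has a $\gamma$-element and the Baum--Connes conjecture holds for $C^*_r(G,\Sigma)$, then the condition in its last sentence is also necessary for the reduced algebra (Remark~\ref{rem:sharp}).

Following Cuntz \cite{Cu} and Julg--Valette \cite{JV}, we say that $G$ is \emph{$K$-amenable} if $1\in R(G)$ is represented on a module weakly contained in the regular one. Taking $x=1$, we obtain:

\begin{corollary}\label{intro:Kamenable}
If $G$ is $K$-amenable, or more generally if $1\in R(G)$ is tempered, then $C^*(G,\Sigma)$ and $C^*_r(G,\Sigma)$ satisfy the UCT for every twist $\Sigma$. In particular, a separable C*-algebra satisfies the UCT if it has a Cartan subalgebra with $K$-amenable Weyl groupoid.
\end{corollary}

The unit is tempered for every groupoid with the Haagerup property, so this contains the UCT theorems of \cite{Tu,BL,KLS}. It also covers groupoids without the Haagerup property, such as probability measure preserving actions of $\Zz^2\rtimes SL_2(\Zz)$ on compact spaces.

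In \cite[Proposition~1.6]{BL}, crossed products by actions preserving a Cartan subalgebra are treated under the assumption that they are nuclear. This assumption can be exchanged for one on the group.

\begin{proposition}\label{intro:crossed}
Let $A$ be a separable, nuclear C*-algebra with a Cartan subalgebra $B$. If a countable $K$-amenable group $\Gamma$ acts on $A$ and leaves $B$ globally invariant, then $A\rtimes_r\Gamma$ satisfies the UCT.
\end{proposition}

The same construction applies to the assembly map.

\begin{theorem}\label{intro:BC}
If $G$ is \'etale and $1\in R(G)$ is tempered, then $G$ satisfies the Baum--Connes conjecture with coefficients.
\end{theorem}

Let us describe the proof. We represent $x$ by an unbounded operator $q$, and $x^n$ by $D_n=n^{-1/2}(q_1+\dots+q_n)$ on the $n$-th tensor power. As the $q_i$ anticommute, the failure of $D_n$ to be equivariant is bounded uniformly in $n$. On the other hand, averages $n^{-1}(a_1+\dots+a_n)$ of compact operators become central as $n\to\infty$. They generate a commutative algebra, and $G$ acts properly on its spectrum. This lets us make sense of the series $\sum_nx^n$ modulo algebras satisfying the UCT, and an Eilenberg swindle concludes the argument.

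Several ingredients have a history. Central averages and Clifford fluctuations are familiar from mean field theory and quantum central limit theorems \cite{RW,Hu}. The resulting proper algebra plays the role of the one in \cite{HK,Tu}, and we filter it by type I subalgebras as Tu does. The properness argument is modelled on the space of measures of mass greater than $1/2$ in \cite{KS}. Cycles that are local over a proper space are the basis of Nishikawa's direct splitting method \cite{Ni}.

We do not solve the UCT problem, nor do we decide whether nuclearity suffices for groupoids that are not \'etale. We also do not exhibit a $K$-amenable groupoid that is out of reach of the strong Baum--Connes conjecture. The point is that no form of that conjecture has to be assumed.

The paper is organized as follows. In Section~\ref{sec:prelim}, we introduce tempered classes and choose good representatives for them. Section~\ref{sec:powers} is devoted to tensor powers. Theorem~\ref{intro:main}, Corollary~\ref{intro:Kamenable} and Proposition~\ref{intro:crossed} are proved in Section~\ref{sec:UCT}, and Theorem~\ref{intro:BC} in Section~\ref{sec:BC}.

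\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is a second countable, locally compact, Hausdorff groupoid with Haar system $\lambda$ and unit space $X$. Its range and source maps $r,s$ are then open. We use Le Gall's theory $KK^G$ \cite{LeG} and write Kasparov products as compositions. All $G$-algebras are separable and trivially graded, and $\otimes_X$ is the maximal balanced tensor product, which preserves extensions.

A $G$-algebra is \emph{proper} if it is an $\Omega\rtimes G$-algebra for a locally compact proper $G$-space $\Omega$. Its full and reduced crossed products then agree, since they are crossed products by the proper groupoid $\Omega\rtimes G$. If the algebra is also type I, then so is its crossed product \cite[Proposition~10.3]{Tu}.

A \emph{$G$-module} is a countably generated Hilbert $C_0(X)$-module $E$ with a continuous action of $G$ by unitaries $U_g\colon E_{s(g)}\to E_{r(g)}$. For a field of operators $S$ between $G$-modules, put
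$$\partial S(g)=U_gS_{s(g)}U_g^*-S_{r(g)}.$$
A field of operators over $X$ or over $G$ is \emph{locally compact} if its product with every compactly supported continuous function is a compact module map. Elements of $R(G)$ are represented by cycles $(E,F)$, where $E$ is a graded $G$-module and $F$ is an odd self-adjoint contraction such that $1-F^2$ and $\partial F$ are locally compact.

\begin{definition}\label{def:tempered}
The \emph{coefficients} of a $G$-module $E$ are the functions
$$c_{\xi,\eta}(g)=\langle \xi_{r(g)},U_g\eta_{s(g)}\rangle,\qquad \xi,\eta\in E.$$
We call $E$ a \emph{$C_0$-module} if all coefficients lie in $C_0(G)$. We say that $E$ is \emph{weakly contained} in $L$ if, for all $\xi_1,\dots,\xi_k\in E$, every compact $K\subseteq G$ and every $\ve>0$, there are $\eta_1,\dots,\eta_k\in L^{\oplus\infty}$ with $|c_{\xi_i,\xi_j}-c_{\eta_i,\eta_j}|<\ve$ on $K$. A class in $R(G)$ is \emph{tempered} if it is represented on a module that is weakly contained in a $C_0$-module.
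\end{definition}

\begin{remark}\label{rem:examples}
The regular module $L^2(G)$ is a $C_0$-module. So the unit is tempered if $G$ is $K$-amenable. If $G$ is amenable, then the trivial module $C_0(X)$ is weakly contained in $L^2(G)$, see \cite[\S2.2]{ADR}, and hence $G$ is $K$-amenable.

If $G$ has the Haagerup property, witnessed by a locally proper function $\ell$ of negative type, then the GNS modules of the functions $e^{-\ell/n}$ are $C_0$-modules. Their direct sum weakly contains $C_0(X)$, so the unit is again tempered.

Finally, every class that factors through a proper $G$-algebra is tempered. Indeed, the module of the Kasparov product carries a nondegenerate covariant representation of $C_0(\Omega)$, and the vectors compactly supported over $\Omega$ have compactly supported coefficients.
\end{remark}

We use quasicentral approximate units in the following form. Let $k\in\cK(E)$ be a strictly positive contraction, even if $E$ is graded. Consider the operators $e=\varphi(k)$, where $\varphi\in C_c(0,1]$, $0\leq\varphi\leq1$, and $\varphi=1$ on $[t,1]$. For each $t$ they form a convex set, and as $t\to0$ they form an approximate unit. Over compact sets, $\partial e$ and the commutator of $e$ with a given adjointable operator tend to zero weakly. By the Hahn--Banach theorem, they can be made arbitrarily small in norm. We fix compact sets $X_n\subseteq X$ and $G_n\subseteq G$ whose interiors increase to $X$ and $G$.

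The first lemma is a version of Voiculescu's theorem, proved by Arveson's method \cite{Ar}.

\begin{lemma}\label{lem:C0}
Every tempered class is represented on a $C_0$-module all of whose fibres are nonzero.
\end{lemma}

\begin{proof}
After adding a degenerate cycle, we may assume that the even and the odd part are the same $G$-module $E$, which is weakly contained in a $C_0$-module $L$. The cycle is then an operator $u$ on $E$ which is unitary modulo locally compact operators, with $\partial u$ locally compact. We may assume that $L\cong L^{\oplus\infty}$ and that $L$ contains $L^2(G)$.

Choose an increasing approximate unit $(e_n)$ of $\cK(E)$, with $e_0=0$, such that $d_n=(e_n-e_{n-1})^{1/2}$ satisfies $\norm{\partial d_n}\leq2^{-n}$ on $G_n$ for $n\geq2$. Approximate $d_n$ by a finite sum $\sum_i|\xi_i\rangle\langle\zeta_i|$ with compactly supported $\xi_i,\zeta_i$. By weak containment, there are $\eta_i\in L$ whose coefficients approximate those of the $\xi_i$ on $G_n$ and on a compact neighbourhood in $X$ of the supports of the $\xi_i$. After multiplying the $\eta_i$ by a cutoff function, the approximation holds on $G_n\cup X$. Hence we can arrange that $W_n=\sum_i|\eta_i\rangle\langle\zeta_i|$ satisfies
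$$\norm{W_n^*U_gW_n-d_nU_gd_n}\leq4^{-n}\qquad(g\in G_n\cup X).$$
Expanding $(U_gW_n-W_nU_g)^*(U_gW_n-W_nU_g)$, we get $\norm{\partial W_n}^2\leq\norm{\partial d_n}^2+4\cdot4^{-n}$ on $G_n$. Thus $W=(W_n)_n\colon E\to L^{\oplus\infty}\cong L$ is adjointable, and $W^*W-1$ and $\partial W$ are locally compact.

Put $v=WuW^*+1-WW^*$, and consider on $E\oplus L$ the operator
$$S=\begin{pmatrix}0&W^*\\W&1-WW^*\end{pmatrix}.$$
Modulo locally compact operators, $S$ is an invariant self-adjoint unitary and $S(u\oplus1)S=1\oplus v$. The path $\frac12(1+S)+\frac12e^{it}(1-S)$, $0\leq t\leq\pi$, connects $1$ to $S$ through such invariant unitaries. So $u$ and $v$ define the same class.
\end{proof}

Let $B$ be a $G$-algebra with an invariant self-adjoint unitary multiplier $\theta$. An \emph{unbounded cycle} over $B$ is a regular self-adjoint operator $Q$ on $B$ which anticommutes with $\theta$, such that $C_0(X)(Q\pm i)^{-1}\subseteq B$ and $\partial Q$ is bounded over compact subsets of $G$. Its bounded transform $F_Q=Q(1+Q^2)^{-1/2}$, acting on the Hilbert module $B$ graded by $\theta$, defines a class $[Q]\in KK^G(C_0(X),B)$. Indeed, the formula
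$$F_Q=\frac1\pi\int_0^\infty\Big((Q+i\sqrt{1+t^2})^{-1}+(Q-i\sqrt{1+t^2})^{-1}\Big)\,dt$$
shows that a bounded perturbation of $Q$ changes $F_Q$ by a norm convergent integral of differences of resolvents. By Baaj and Julg \cite{BJ}, exterior products are given by
\begin{equation}\label{eq:BJ}
[Q]\otimes_X[Q']=[Q\otimes1+\theta\otimes Q'].
\end{equation}
Their argument applies here because the conditions that identify a cycle as a Kasparov product do not involve the action. The next lemma is also an adaptation of \cite{BJ}.

\begin{lemma}\label{lem:unbounded}
Let $(L,F)$ be a cycle for $R(G)$. There is an odd, regular, self-adjoint operator $q$ on $L$ such that $(q\pm i)^{-1}$, $\partial q$ and $F_q-F$ are locally compact.
\end{lemma}

\begin{proof}
Put $N=(1-F^2)^{1/2}$. Choose $e_n=\varphi_n(k)$ as above, with $\varphi_n=1$ on $[1/n,1]$, such that $[e_n,F]$ and $(1-e_n)N$ have norm at most $2^{-n}$ over $X_n$, and $\partial e_n$ and $(1-e_n)\partial F$ have norm at most $2^{-n}$ over $G_n$. The function $1+\sum_n(1-\varphi_n)$ is continuous on $(0,1]$ and tends to infinity at $0$. So $h=1+\sum_n(1-e_n)$ is a regular positive operator with compact inverse.

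A vector lies in the domain of $h$ if and only if the partial sums of this series converge on it. Our estimates therefore show that, over compact sets, $F$ and the action preserve this domain, and that $[h,F]$, $hN$, $\partial h$ and $h\,\partial F$ are locally compact. Let $q=\frac12(Fh+hF)=hF-\frac12[h,F]$. Then $\partial q$ is locally compact.

The other claims can be checked over a compact subset of $X$. Let
$$\widetilde F=\begin{pmatrix}F&N\\N&-F\end{pmatrix},\qquad\tilde h=h\oplus h,\qquad h'=\tfrac12(\tilde h+\widetilde F\tilde h\widetilde F).$$
Then $\widetilde F$ is a self-adjoint unitary, and $h'$ is a positive bounded perturbation of $\tilde h$ which commutes with $\widetilde F$. Hence $\widetilde Fh'$ is regular and self-adjoint with compact resolvent, and its bounded transform is $\widetilde F$ modulo compact operators. It differs from $q\oplus(-q)$ by a bounded self-adjoint operator, and the claims follow.
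\end{proof}

\section{Tensor powers of a tempered class}\label{sec:powers}

Fix a tempered class $x$. By Lemmas~\ref{lem:C0} and~\ref{lem:unbounded}, it is represented by a $C_0$-module $L$ with nonzero fibres, grading operator $\theta$ and unbounded operator $q$. Let $L^{\otimes n}$ be the $n$-th tensor power over $C_0(X)$, and put
$$\cK_n=\cK(L^{\otimes n}),\qquad I=\bigoplus_{n\geq0}\cK_n,\qquad\fB=C_0(X)\cdot\prod_{n\geq0}\cK_n.$$
We identify each $\cK_n$ with $\cK_0=C_0(X)$ in $KK^G$ by means of the Morita equivalence $L^{\otimes n}$.

For an even operator $a$ on $L$, let $a_i$ be $a$ acting on the $i$-th factor. For an odd operator $b$, let $b_i=\theta^{\otimes(i-1)}\otimes b\otimes1^{\otimes(n-i)}$. Define the sequences
$$\mu(a)=\Big(\frac1n\sum_{i=1}^na_i\Big)_n,\qquad\psi(b)=\Big(\frac1{\sqrt n}\sum_{i=1}^nb_i\Big)_n,$$
with entry $0$ at $n=0$. We write $\theta$ also for $(\theta^{\otimes n})_n$, and set
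$$D=\psi(q),\qquad T=(1+D^2)^{-1}.$$
Operators on different factors commute in the graded sense. With braces denoting anticommutators, the $n$-th components therefore satisfy
\begin{equation}\label{eq:relations}
\begin{gathered}
{}[\mu(a),\mu(a')]=\tfrac1n\mu([a,a']),\qquad[\mu(a),\psi(b)]=\tfrac1n\psi([a,b]),\\
\{\psi(b),\psi(b')\}=\mu(\{b,b'\}).
\end{gathered}
\end{equation}
In particular $D^2=\mu(q^2)$. Moreover $\norm{\mu(a)}\leq\norm a$, and $\norm{\psi(b)}\leq\norm b$ for self-adjoint $b$. By \eqref{eq:BJ}, the component $D_n$ is an unbounded cycle over $\cK_n$ representing $x^n$. Thus $f\varphi(D)\in\fB$ for $f\in C_0(X)$ and $\varphi\in C_0(\Rz)$.

From now on, $a$ denotes an even element of $\cK(L)$ and $b$ an odd self-adjoint one. We call such an element \emph{smooth} if it has the form $\chi(q)c\chi(q)$, where $\chi\in C_c(\Rz)$ is real and even and $c\in\cK(L)$ has compact support in $X$. Smooth elements are dense. If one argument in \eqref{eq:relations} is smooth, the other may be replaced by $q$ or $q^2$. To see this, compute in each fibre on the span of the tensor products of eigenvectors of $q^2$, which is an invariant core.

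\begin{lemma}\label{lem:relations}
As multipliers of $\fB/I$, the elements $T$ and $\mu(a)$ commute with each other, with all $\mu(a')$ and $\psi(b)$, and with $\theta$ and $DT$. For smooth $b$, we have $\{DT,\psi(b)\}=T\mu(\{q,b\})$.
\end{lemma}

\begin{proof}
By density, we may assume that $a$ and $b$ are smooth. By \eqref{eq:relations}, the $n$-th components of $[\mu(a),\mu(a')]$, $[\mu(a),\psi(b)]$, $[\mu(a),D]$ and $[D^2,\psi(b)]$ have norm $O(1/n)$. The same follows for $[\mu(a),(D\pm i)^{-1}]$ and for $[\psi(b),T]=T[D^2,\psi(b)]T$. Finally,
$$\{DT,\psi(b)\}=T\mu(\{q,b\})+T[D^2,\psi(b)]TD,$$
and the last term is $O(1/n)$.
\end{proof}

We define three subspaces of $\fB/I$.
\begin{itemize}
\item $\cZ$ is the closed linear span of the elements $fT^j\mu(a^{1})\cdots\mu(a^{k})$, where $f\in C_0(X)$, $j\geq1$, $k\geq0$, and $a^1,\dots,a^k\in\cK(L)$ are even.
\item $V$ is the closed real span of the elements $zDT$ and $z\psi(b)$, where $z\in\cZ$ is self-adjoint.
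\item $P$ is the C*-algebra generated by $\cZ$, $\theta\cZ$ and $V$.
\end{itemize}
Let $\tP\subseteq\fB$ be the preimage of $P$.

By Lemma~\ref{lem:relations}, $\cZ=C_0(\Omega)$ is a central nondegenerate subalgebra of $P$. Here $\Omega$ is a second countable, locally compact space with a map $p\colon\Omega\to X$. The multipliers $T$ and $\mu(a)$ are continuous functions on $\Omega$, and $T$ is strictly positive.

The elements of $V$ are self-adjoint and anticommute with $\theta$. Their anticommutators lie in $\cZ$, by Lemma~\ref{lem:relations}, \eqref{eq:relations} and $(DT)^2=T-T^2$. So $V$ is a real Hilbert module over $\Omega$ with inner product $\frac12\{v,v'\}$.

Since $DT^{1+\ve}\to DT$ in norm as $\ve\to0$, the algebra $\tP$ contains all $f\varphi(D)$. It is generated by $I$ and the products of these elements with words in $\theta$, $\mu(a)$ and $\psi(b)$. Such words are multipliers of $\tP$.

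These definitions make sense over any base space and do not involve the action.

\begin{lemma}\label{lem:perturb}
Replacing $q$ by $q+\delta$, where $\delta$ is odd, self-adjoint and locally compact, does not change $\cZ$, $V$, $P$ or $\tP$.
\end{lemma}

\begin{proof}
Denote the new objects by primes. By symmetry, it suffices to prove $\cZ'\subseteq\cZ$ and $V'\subseteq V$. We have $D'=D+\psi(\delta)$. Over a compact subset of the base, its resolvents depend continuously on $\delta$, uniformly in $n$. So we may assume that $\delta$ is smooth.

Then $D'^2=D^2+\mu(a)$ with $a=\{q,\delta\}+\delta^2$. The element $1+\mu(a)T=(1+D'^2)T$ has the bounded inverse $1-\mu(a)T'$, and
$$T'=T(1+\mu(a)T)^{-1},\qquad D'T'=(DT+\psi(\delta)T)(1+\mu(a)T)^{-1}.$$
Modulo $I$, the inverse lies in the commutative unital C*-algebra generated by $T$ and $\mu(a)$, which multiplies $\cZ$ into itself. Both inclusions follow.
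\end{proof}

We can now let $G$ act. Let $\pi\colon Y\to X$ be a continuous open map, and let $\fB_Y$ be the analogue of $\fB$ for $\pi^*L$. The norm of $(c_n)\in\fB$ in the fibre at a point of $X$ is the infimum, over the neighbourhoods $O$ of that point, of $\sup_n\sup_O\norm{c_n}$. As $\pi$ is open, the natural map $\pi^*\fB\to\fB_Y$ is isometric on fibres, hence injective. It identifies the pullbacks of $I$, $\cZ$, $V$ and $\tP$ with the corresponding objects for $(\pi^*L,\pi^*q)$.

Apply this to $r$ and $s$. The unitary $U$ carries $(s^*L,s^*q)$ to $(r^*L,r^*q+\partial q)$. By Lemma~\ref{lem:perturb}, conjugation by the tensor powers of $U$ is an isomorphism $s^*\tP\to r^*\tP$, and it inherits the cocycle identity from $U$. Thus $\tP$ and $P$ are $G$-algebras, $\Omega$ is a $G$-space, and $V$ is an equivariant Hilbert module over $\Omega$.

The operator $D$ is regular on $\tP$, because $T$ acts with dense range on $I$ and on $P$. Since $\partial D=\psi(\partial q)$ is bounded over compact subsets of $G$, we obtain a class
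$$\beta=[D]\in KK^G(C_0(X),\tP).$$

\begin{lemma}\label{lem:proper}
The action of $G$ on $\Omega$ is proper.
\end{lemma}

\begin{proof}
Let $\Omega_0\subseteq\Omega$ be compact. Choose $f\in C_c(X)$ with $0\leq f\leq1$ and $f=1$ on $p(\Omega_0)$. Choose $\ve>0$ with $T\geq4\ve$ on $\Omega_0$, and put $a=f(1+\ve q^2)^{-1}$. From $(1+\ve q^2)^{-1}\geq1-\ve q^2$, we get $\mu(a)\geq f(1-\ve D^2)$ for $n\geq1$. These operators commute with $T$, so $T\mu(a)\geq f(T-\ve)$. Hence $\mu(a)\geq3/4$ on $\Omega_0$.

Suppose that $\omega$ and $g^{-1}\omega$ lie in $\Omega_0$. Over $G$, the map $\mu$ is contractive and $C_0(G)$-linear. Therefore
\begin{align*}
\tfrac32\leq\mu(a)(\omega)+\mu(a)(g^{-1}\omega)&\leq\norm{a_{r(g)}+U_ga_{s(g)}U_g^*}\\
&\leq1+\big\|a_{r(g)}^{1/2}U_ga_{s(g)}^{1/2}\big\|.
\end{align*}
The last norm vanishes at infinity on $G$, as one sees by approximating $a^{1/2}$ by finite rank operators on the $C_0$-module $L$. So $g$ lies in a compact set depending only on $\Omega_0$.
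\end{proof}

\begin{lemma}\label{lem:typeI}
$P$ is the closure of an increasing union of type I $\Omega\rtimes G$-subalgebras.
\end{lemma}

\begin{proof}
For compactly supported $v\in V$, define an operator on the fibre $V_\omega$ by
$$k_v(\omega)=\int|g\cdot v_{g^{-1}\omega}\rangle\langle g\cdot v_{g^{-1}\omega}|\,d\lambda^{p(\omega)}(g).$$
By Lemma~\ref{lem:proper}, this is a continuous, invariant field of positive compact operators. It is bounded, since its norm is an invariant function that vanishes outside the saturation of the support of $v$. Let $v$ run through a sequence with dense span, and add up the $k_v$ with sufficiently small positive weights. We get an invariant field $k$ of compact operators which is injective in every fibre, because $\lambda$ has full support.

The submodules $V^\ve=\overline{(k-\ve)_+V}$, $\ve>0$, are invariant and have finite-dimensional fibres. They increase as $\ve\to0$, and their union is dense. Let $P^\ve$ be generated by $\cZ$, $\theta\cZ$ and $V^\ve$. Its fibre at $\omega$ is a quotient of the complex Clifford algebra of $V^\ve_\omega\oplus\Rz\theta$, so it is finite-dimensional. Hence $P^\ve$ is type I.
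\end{proof}

It remains to compare consecutive tensor powers. Write $\tP=C_0(X)\oplus\tP_+$ and $I=C_0(X)\oplus I_+$, where the second summands consist of the components $n\geq1$. Since $D_0=0$, we have $\beta=1\oplus\beta_+$ with $\beta_+=[D_+]$.

\begin{lemma}\label{lem:shift}
There are a $G$-algebra $R$ which contains $\tP_+$ and has $I_+$ as an ideal, and a class $\sigma\in KK^G(\tP,R)$, with the following properties.
\begin{enumerate}
\item[(i)] $R/I_+$ is an equivariant quotient of $P\otimes_X\cT$ for a type I $G$-algebra $\cT$.
\item[(ii)] The restriction of $\sigma$ to $\cK_n$ is $x\in KK^G(\cK_n,\cK_{n+1})$, followed by the inclusion $\cK_{n+1}\subseteq R$.
\item[(iii)] $\sigma\circ\beta=\iota\circ\beta_+$, where $\iota\colon\tP_+\to R$ is the inclusion.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cT\subseteq C_b((0,1],\cK(L))$ be generated by $C_0((0,1],\cK(L))$ and the functions
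$$w\mapsto f\varphi(wq),\qquad w\mapsto f\varphi(wq)\theta\qquad(f\in C_0(X),\ \varphi\in C_0(\Rz)).$$
Modulo the type I ideal $C_0((0,1],\cK(L))$, this is a quotient of $C_0(X)\otimes(C_0(\Rz)\rtimes\Zz_2)$. So $\cT$ is type I. As $w\to0$, we have $\varphi(wq+w\,\partial q)-\varphi(wq)\to0$ uniformly over compact subsets of $G$. Hence $\cT$ is a $G$-algebra, by the argument used for $\tP$. The operator $Q=(wq)_w$ is an unbounded cycle over $\cT$. The evaluations at the points of $(0,1]$ are homotopic, so each of them maps $[Q]$ to $x$.

Put $w_0=1$ and $w_n=n^{-1/2}$ for $n\geq1$. Define
$$\rho\colon\tP\otimes_X\cT\to\fB,\qquad\rho(c\otimes t)_{n+1}=c_n\otimes t(w_n),$$
with component $0$ equal to zero. Let $R$ be the image of $\rho$. Over $G$, the map $\rho$ intertwines the action with conjugation by $U$. So $R$ is a $G$-algebra and $\rho$ is equivariant. We have $\rho(I\otimes_X\cT)=I_+$, which gives (i). The class $\sigma=\rho\circ(1_{\tP}\otimes_X[Q])$ satisfies (ii).

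By \eqref{eq:BJ}, $\sigma\circ\beta$ is represented by the unbounded cycle $D'$ over $R$ with components
$$D'_{n+1}=D_n\otimes1+\theta\otimes w_nq.$$
Thus $D'_1=D_1$ and $D'_{n+1}=\sqrt{(n+1)/n}\,D_{n+1}$ for $n\geq1$. These factors tend to $1$. Hence $f(\varphi(D')-\varphi(D_+))$ and $f(F_{D'}-F_{D_+})$ lie in $I_+$ for $f\in C_0(X)$ and $\varphi\in C_0(\Rz)$. In particular, $f\varphi(D_+)\in R$.

The multipliers $\theta$, $\mu(a)$ and $\psi(b)$ of $\tP_+$ differ by sequences tending to zero in norm from the images under $\rho$ of $\theta\otimes\theta$, $\mu(a)\otimes1$ and $\psi(b)\otimes1$. So $R$ contains the generators of $\tP_+$. The inclusion is nondegenerate, since $\tP_+$ contains $I_+$ and all $f\varphi(D')$. Therefore $\iota\circ\beta_+$ is represented by $F_{D_+}$ on the module $R$. This is a locally compact perturbation of $F_{D'}$, which proves (iii).
\end{proof}

\section{The UCT for twisted groupoid C*-algebras}\label{sec:UCT}

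We keep the notation of Section~\ref{sec:powers}. Fix a $G$-algebra $A$, and let $\rtimes$ denote either the full or the reduced crossed product. By descent \cite{LeG},
$$\Phi(B)=(A\otimes_XB)\rtimes G$$
defines a functor $KK^G\to KK$, which preserves countable direct sums. Put $M=A\rtimes G$ and $x_A=\Phi(x)\in KK(M,M)$. We identify each $\Phi(\cK_n)$ with $M$ in $KK$.

\begin{lemma}\label{lem:extend}
Let $(B,J)$ be $(\tP,I)$ or $(R,I_+)$. Then
$$0\to\Phi(J)\to\Phi(B)\to\Phi(B/J)\to0$$
is exact. If $A$ is type I and $C$ is separable with $K_*(C)=0$, then restriction to the ideals $\Phi(\cK_n)\subseteq\Phi(J)$ is an isomorphism
$$KK(\Phi(B),C)\cong\prod_nKK(M,C).$$
\end{lemma}

\begin{proof}
The sequence is exact for full crossed products. In the reduced case, $\Phi(B)/\Phi(J)$ lies between the full and the reduced crossed product of $A\otimes_X(B/J)$. These agree, since $B/J$ is proper by Lemmas~\ref{lem:proper} and~\ref{lem:shift}(i).

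Now let $A$ be type I. The algebra $\Phi(B/J)$ is a quotient of $(A'\otimes_XP)\rtimes G$, where $A'$ is the type I algebra $A$ or $A\otimes_X\cT$. For the subalgebras $P^\ve$ of Lemma~\ref{lem:typeI}, the algebra $A'\otimes_XP^\ve$ is proper and type I, so its crossed product is type I. Thus $\Phi(B/J)$ is the closure of an increasing union of type I algebras. It is therefore nuclear and satisfies the UCT.

By the Choi--Effros theorem, the extension is semisplit. Since $KK_*(\Phi(B/J),C)=0$, the six-term exact sequence gives $KK(\Phi(B),C)\cong KK(\Phi(J),C)$. Finally, $KK$ turns countable direct sums in the first variable into products.
\end{proof}

\begin{theorem}\label{thm:main}
Let $A$ be a separable type I $G$-algebra and $x\in R(G)$ a tempered class. Then $M[x_A^{-1}]$ satisfies the UCT. If $x_A$ is invertible, then $M=A\rtimes G$ satisfies the UCT.
\end{theorem}

\begin{proof}
Let $C$ be separable with $K_*(C)=0$. Given a sequence $u=(u_n)_{n\geq0}$ in $KK(M,C)$, let $\hat u\in KK(\Phi(\tP),C)$ be the class corresponding to it under Lemma~\ref{lem:extend}. Set
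$$\Sum(u)=\hat u\circ\Phi(\beta)\in KK(M,C).$$
One should think of this as $\sum_nu_nx_A^n$. We claim that
\begin{align}
\Sum(u_0,u_1,\dots)\,x_A&=\Sum(u_0x_A,u_1x_A,\dots),\label{eq:linear}\\
\Sum(u_0,u_1,\dots)&=u_0+\Sum(u_1x_A,u_2x_A,\dots).\label{eq:shift}
\end{align}

Exterior products commute, so $\beta\circ x=(1_{\tP}\otimes_Xx)\circ\beta$. The class $\hat u\circ\Phi(1_{\tP}\otimes_Xx)$ restricts to $u_nx_A$ on $\Phi(\cK_n)$. This proves \eqref{eq:linear}.

For \eqref{eq:shift}, let $v\in KK(\Phi(R),C)$ be the class that restricts to $u_n$ on $\Phi(\cK_n)$ for all $n\geq1$. By uniqueness in Lemma~\ref{lem:extend}, we have $\hat u=u_0\oplus(v\circ\Phi(\iota))$. Lemma~\ref{lem:shift}(iii) yields
$$\Sum(u)=u_0+v\circ\Phi(\iota\circ\beta_+)=u_0+v\circ\Phi(\sigma)\circ\Phi(\beta).$$
By Lemma~\ref{lem:shift}(ii), $v\circ\Phi(\sigma)$ restricts to $u_{n+1}x_A$ on $\Phi(\cK_n)$. So the last term is $\Sum(u_1x_A,u_2x_A,\dots)$, as claimed.

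Now consider the endomorphism
$$\Delta(u)=(u_n-u_{n+1}x_A)_n$$
of $\prod_nKK(M,C)$. If $\Delta(u)=0$, then \eqref{eq:shift} reads $\Sum(u)=u_0+\Sum(u)$, so $u_0=0$. The same applies to every tail of $u$. Hence $\Delta$ is injective. For arbitrary $u$, put $u'_k=\Sum(u_k,u_{k+1},\dots)$. By \eqref{eq:linear} and \eqref{eq:shift}, we have $\Delta(u')=u$. Hence $\Delta$ is surjective.

The homotopy colimit is defined by an exact triangle
$$\bigoplus_nM\to\bigoplus_nM\to M[x_A^{-1}],$$
whose first map induces $\Delta$ on $KK(-,C)$. As $\Delta$ is bijective for $C$ and for its suspension, $KK_*(M[x_A^{-1}],C)=0$. So $M[x_A^{-1}]$ satisfies the UCT. If $x_A$ is invertible, then $M[x_A^{-1}]$ is $KK$-equivalent to $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:main} and Corollary~\ref{intro:Kamenable}]
For every twist $\Sigma$, there are a Hilbert $C_0(X)$-module $H$ and an action of $G$ on $A=\cK(H)$ such that $C^*(G,\Sigma)$ and $C^*_r(G,\Sigma)$ are Morita equivalent to the full and the reduced crossed product of $A$, respectively. See \cite[Proposition~5.1]{EW} and \cite{IKSW}. The action of $R(G)$ on the twisted algebras is the one transported along these equivalences. Since $A$ is type I, Theorem~\ref{thm:main} applies, and the case $x=1$ gives the first assertion of the corollary. The second follows because a separable C*-algebra with a Cartan subalgebra is a reduced twisted C*-algebra of its Weyl groupoid \cite{Re}.
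\end{proof}

If $G$ is \'etale and $C^*_r(G,\Sigma)$ is nuclear, then $G$ is amenable by \cite[Theorem~5.4]{Ta}. By Remark~\ref{rem:examples}, we recover \cite[Theorem~1.1]{BL}.

\begin{remark}\label{rem:sharp}
Suppose that $G$ has a $\gamma$-element, that $A$ is type I, and that $G$ satisfies the Baum--Connes conjecture with coefficients in $A$. Then $A\rtimes_rG$ satisfies the UCT if and only if some tempered class acts invertibly on it. Indeed, $\gamma$ is tempered by Remark~\ref{rem:examples}, and it acts as the identity on the image of the assembly map. For an algebra satisfying the UCT, a $KK$-endomorphism which is bijective on $K$-theory is invertible \cite{RS}.

For instance, the condition holds for $C^*_r(SL_3(\Rz))$, although $SL_3(\Rz)$ has property (T). So it is strictly weaker than $K$-amenability. By Skandalis's examples \cite{Sk}, it cannot be omitted.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{intro:crossed}]
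Write $A=C^*_r(G,\Sigma)$, where $G$ is the Weyl groupoid, which is amenable. The proof of \cite[Proposition~3.4]{BL} identifies $A\rtimes_r\Gamma$ with a reduced twisted C*-algebra of $H=\Gamma\ltimes G$, and this identification does not use nuclearity. By Corollary~\ref{intro:Kamenable}, it suffices to show that $H$ is $K$-amenable.

Let $c\colon H\to\Gamma$ be the projection. Pulling back a cycle along $c$, we represent $1\in R(H)$ on a module weakly contained in $C_0(X)\otimes\ell^2(\Gamma)$. It remains to see that the latter is weakly contained in $L^2(H)$.

Choose $\eta\in C_c(G)\subseteq L^2(H)$ such that $c_{\eta,\eta}$ is close to $1$ on a large compact subset of $G$. For $t\in\Gamma$, let $\eta_t$ be the left translate of $\eta$ by the bisection $\{t\}\times X$. Then $c_{\eta_t,\eta_{t'}}(h)$ vanishes unless $c(h)t'=t$. In that case it is close to $1$, for $t,t'$ in a prescribed finite set and $h$ in a prescribed compact set. So the coefficients of the vectors $f\eta_t$ approximate those of the vectors $f\otimes\delta_t$, and the latter span a dense subspace.
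\end{proof}

\section{On the Baum--Connes conjecture}\label{sec:BC}

In this section, $G$ is \'etale. A $G$-algebra $N$ is \emph{weakly contractible} if it is zero in $KK^H$ for every proper open subgroupoid $H\subseteq G$. We use two facts from \cite[Theorems~B and~C]{BP}. First, a $G$-algebra which is both proper and weakly contractible is zero in $KK^G$. Second, the assembly map with coefficients in $A$ fits into a long exact sequence whose third term is $K_*(N\rtimes_rG)$, for a weakly contractible $N$ depending on $A$. Theorem~\ref{intro:BC} is therefore the case $x=1$ of the following.

\begin{theorem}
Let $x\in R(G)$ be tempered and let $N$ be weakly contractible. Then every element of $K_*(N\rtimes_rG)$ is annihilated by some power of $x$.
\end{theorem}

\begin{proof}
Define $\Phi$ using the coefficient algebra $N$ and reduced crossed products. The algebra $N\otimes_XP$ is proper and weakly contractible, so $K_*(\Phi(P))=0$. By the first assertion of Lemma~\ref{lem:extend}, the inclusion of $I$ induces an isomorphism
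$$\bigoplus_{n\geq0}K_*(N\rtimes_rG)\cong K_*(\Phi(\tP)).$$
For $z\in K_*(N\rtimes_rG)$, the element $\Phi(\beta)_*z$ thus has only finitely many nonzero components. Its $n$-th component is obtained from the projection $\tP\to\cK_n$, which maps $\beta$ to $[D_n]=x^n$. Hence $x^nz=0$ for all large $n$.
\end{proof}

\end{document}
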